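\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\PP{\mathbb{P}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\OO{\mathcal{O}}
\def\Aut{\mathrm{Aut}}
\def\Pic{\mathrm{Pic}}
\def\DF{\mathrm{DF}}
\def\ini{\mathrm{in}}
\def\gr{\mathrm{gr}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Chow instability and non-separatedness of K-stable manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove K-stability of a class of quadric bundles over abelian varieties. In every dimension at least five this gives K-stable manifolds with finite automorphism group that are Chow unstable for every power of the polarisation. It also gives a family of K-stable manifolds with infinitely many non-isomorphic smooth K-stable limits, and K-stable manifolds with infinite automorphism group.
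\end{abstract}

\section{Introduction}

This paper is about how far K-stability of a polarised manifold $(X,L)$ behaves like stability in Geometric Invariant Theory. The Futaki invariant is a limit of Chow weights. One therefore hopes that a K-stable manifold is Chow stable for high powers of $L$, that its automorphism group is finite, and that K-stable manifolds form a separated moduli space. We show that all three statements are false.

The basic positive result is due to S.K.\ Donaldson \cite{D1}: if $\Aut(X,L)$ is finite and $c_1(L)$ contains a constant scalar curvature K\"ahler (cscK) metric, then $(X,L)$ is asymptotically Chow stable. Asymptotic Chow semistability implies K-semistability \cite{RT}. J.\ Keller and J.\ Ross \cite{KR} used projectivisations of strictly Gieseker stable bundles to show that Chow stability of a single embedding does not suffice. In the other direction, K-polystability does not imply asymptotic Chow semistability for manifolds with a torus action (H.\ Ono, Y.\ Sano and N.\ Yotsutani \cite{OSY}), nor for orbifolds (Y.\ Odaka \cite{Od}). For manifolds with finite automorphism group, T.\ Mabuchi and Y.\ Nitta \cite{MN} obtained asymptotic Chow stability from a strengthening of K-stability. For K-stability itself the implication would follow from the Yau--Tian--Donaldson conjecture. That conjecture holds for uniform K-stability by work of A.\ Trusiani \cite{Tr}, while J.\ Liu \cite{Liu} has given a counterexample to its original form, with connected automorphism group $\CC^*$.

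Uniqueness of K-stable limits was announced in the preprint \cite{OT}, and is listed as an open problem in \cite{HH}. H.\ Blum and C.\ Xu \cite{BX} proved it for anticanonically polarised Fano varieties, together with finiteness of the automorphism group, and M.\ Hattori \cite{Hat} proved it for specially K-stable varieties. Related results and conjectures on automorphism groups are in \cite{ACC,ABHX,CD}.\smallskip

In the following statements K-stability is tested on all normal ample test configurations, of any exponent.

\begin{theorem}\label{thm:chow}
For every $n\ge5$ there is a K-stable polarised manifold $(X,L)$ of dimension $n$, with $\Aut(X,L)$ finite, such that for every $k$ with $L^k$ very ample the embedding of $X$ by $|L^k|$ is not Chow semistable.
\end{theorem}

\begin{theorem}\label{thm:sep}
For every $n\ge 5$ there are a smooth pointed curve $(T,0)$ and smooth polarised families $\mathcal Y_c\to T$ of relative dimension $n$, indexed by $c\in\CC$, with the following properties.
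\begin{enumerate}
\item Every fibre of every $\mathcal Y_c$ is K-stable.
\item The families are all isomorphic over $T\setminus\{0\}$, where their fibres have finite automorphism group.
\item The fibres over $0$ fall into infinitely many isomorphism classes.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:aut}
For every $n\geq 5$ there is a K-stable polarised manifold $(X,L)$ of dimension $n$ such that $\Aut^0(X,L)$ is the additive group $\mathbb G_a$.
\end{theorem}

Theorem \ref{thm:chow} reverses the phenomenon found in \cite{KR}, and does so for all powers of $L$ at once. Theorem \ref{thm:sep} shows that K-stable manifolds are not parametrised by any Hausdorff moduli space. By \cite{D1} the manifolds of Theorem \ref{thm:chow} have no cscK metric in $c_1(L)$, which also answers a question raised in \cite{Liu,TZ}.\smallskip

All the examples are bundles of quadric threefolds over a product of elliptic curves. Like the projective bundles of \cite{KR}, they come from a non-split extension, and they degenerate to the split bundle. Here, however, the polarisation of the split bundle restricts to a non-torsion line bundle of degree zero on certain elliptic curves. As in O.\ Zariski's example \cite{Za} its section ring is not finitely generated, so this degeneration is not a test configuration.

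The work lies in dealing with all test configurations. We bound the Futaki invariant from below using two toric degenerations of the quadric. Neither bound is sufficient alone, but a convex combination of them is. We then show that a non-trivial test configuration attaining the bound would produce a section of a non-torsion line bundle of degree zero.

The use of concave transforms in K-stability follows G.\ Sz\'ekelyhidi \cite{Sz}, and the functionals on convex functions are weighted versions of Donaldson's \cite{D2}. The toric degenerations are those familiar from varieties of complexity one \cite{IS}, and we control the base by R.\ Pardini's covering trick \cite{Pa}. The closest earlier argument is that of Liu \cite{Liu}, who also treats an arbitrary test configuration by showing that the transform of an initial filtration is affine. We do not use his results.\smallskip

\noindent{\bf Conventions}: We work over $\CC$. The bundle $\PP(E)$ parametrises hyperplanes in the fibres of $E$. The group $\Aut(X,L)$ consists of the automorphisms of $X$ that preserve the isomorphism class of $L$. The fractional part of a real number $\lambda$ is $\{\lambda\}$.

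\section{Preliminaries}

Let $(X,L)$ be a polarised manifold of dimension $n$ and $R_k=H^0(X,L^k)$. A \emph{filtration} $F$ assigns an integer weight $F(s)$ to each non-zero $s\in R_k$, so that the sets $\{F\ge\lambda\}\cup\{0\}$ are subspaces. We require $F(ss')\ge F(s)+F(s')$ and $|F(s)|\le Ck$. We write $\bar w(k)$ for the mean weight of a basis of $R_k$ adapted to $F$. Any two flags in a vector space have a common adapted basis, a fact we use freely.

\subsection{K-stability and Chow stability}

Let $(\mathcal X,\mathcal L)\to\CC$ be a normal ample test configuration, where $\mathcal L$ is a $\mathbb Q$-line bundle, and fix a sufficiently divisible integer $r$. \emph{Whenever a test configuration is given, degrees are multiples of $r$.} For $s\in R_k$ let $F(s)$ be the largest $\lambda$ such that $t^{-\lambda}s$ extends to a section of $\mathcal L^k$. The Futaki invariant $\DF$ is defined by
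\begin{equation}\label{eq:DF}
\bar w(k)=F_0k-\tfrac12\DF+O(1/k).
\end{equation}
We say $(X,L)$ is \emph{K-stable} if $\DF>0$ for every non-trivial $(\mathcal X,\mathcal L)$. The following facts can be found in \cite[Corollary B and Sections 2, 3, 7]{BHJ}.
\begin{enumerate}
\item[(K1)] The ring $\gr_FR=\bigoplus_kH^0(\mathcal X_0,\mathcal L^k)$ is finitely generated.
\item[(K2)] The distribution of $F/k$ converges, and the limit is a Dirac mass if and only if the test configuration is trivial.
\item[(K3)] For suitable $d$, the normalised base change by $t\mapsto t^d$ has reduced central fibre and Futaki invariant at most $d\cdot\DF$. It is non-trivial if $(\mathcal X,\mathcal L)$ is.
\item[(K4)] On the compactification over $\PP^1$ of any normal model dominating $\mathcal X$,
$$F_0=\frac{\mathcal L^{n+1}}{(n+1)L^n},\qquad \DF=\frac{K_{\mathcal X/\PP^1}\cdot\mathcal L^n}{L^n}-\frac{nK_X\cdot L^{n-1}}{L^n}F_0.$$
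\end{enumerate}

\begin{lemma}\label{lem:cover}
Let $X'\to X$ be a finite \'etale Galois cover. Then $F$ extends to a filtration of the section ring of $X'$ that is invariant under the deck group, with the same $F_0$, $\DF$ and $C$. Here $C$ is a suitable bound depending only on $(\mathcal X,\mathcal L)$.
\end{lemma}
\begin{proof}
Take a normal model $\mathcal Z$ dominating both $\mathcal X$ and $X\times\CC$. On it $\mathcal L=L+D$ with $-C\mathcal Z_0\le D\le C\mathcal Z_0$. The \'etale cover $\mathcal Z\times_XX'$ dominates the normalisation of $\mathcal X$ in $X'\times\CC^*$, which is a normal ample test configuration for $X'$. Its filtration restricts to $F$ by normality, and the invariants agree by (K4).
\end{proof}

Suppose $L^k$ is very ample and integer weights are put on a basis of $R_k$. They induce a filtration on the quotient $R_{mk}$ of $S^mR_k$ for $m\gg0$. D.\ Mumford's criterion \cite[Theorem 2.9]{Mum} says that if the embedding is Chow semistable then
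\begin{equation}\label{eq:mumford}
\bar w(k)\le\lim_{m\to\infty}\bar w(mk)/m.
\end{equation}

\subsection{Concave transforms}

Let $\Gamma\subset r\mathbb N\times\ZZ^n$ be a semigroup that generates $r\ZZ\times\ZZ^n$. Its \emph{body} $\Delta$ is the closure of $\bigcup_k\Gamma_k/k$, and is convex. Assume $\Delta$ is bounded.
\begin{enumerate}
\item[(O1)] We have $\#\Gamma_k=\mathrm{vol}(\Delta)k^n+o(k^n)$ \cite{KK,LM}.
\item[(O2)] Let $\varphi$ be superadditive on $\Gamma$ with $|\varphi(k,\gamma)|\le Ck$. There is an upper semicontinuous concave function $\mathcal G\colon\Delta\to[-C,C]$ with $\varphi(k,\gamma)\le k\mathcal G(\gamma/k)$, such that $\varphi(k,\gamma)/k\to\mathcal G(\gamma_\infty)$ whenever $k\to\infty$ and $\gamma/k$ tends to an interior point $\gamma_\infty$ \cite{BC,WN}.
\end{enumerate}
When $\Delta$ is a polytope, $\mathcal G$ is continuous \cite[Theorem 10.2]{Ro}.

We shall work with the tetrahedron
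$$\Sigma=\{p=(i,j,l)\in\mathbb R^3:\ i,j\ge0,\ i+j+|l|\le1\}.$$
Let $\Sigma_k=\Sigma\cap k^{-1}\ZZ^3$, and let $d\sigma$ be the lattice measure on the facets.

\begin{lemma}\label{lem:EM}
If $G$ is continuous and concave on $\Sigma$, and $\rho$ is a polynomial that is non-negative on $\Sigma$, then
$$\sum_{p\in\Sigma_k}\rho G\le k^3\int_\Sigma\rho G\,dp+\frac{k^2}2\int_{\partial\Sigma}\rho G\,d\sigma+o(k^2),$$
with equality if $G$ is constant.
\end{lemma}
\begin{proof}
Each half $\pm l\ge0$ of $\Sigma$ is unimodularly equivalent to the simplex $0\le t_1\le t_2\le t_3\le1$. Triangulate it by the planes on which some $t_h$ or $t_h-t_{h'}$ lies in $k^{-1}\ZZ$. The piecewise linear interpolation of $G$ is at most $G$.

In $\mathbb R^3$ the hat function of a vertex $p$ has integral $k^{-3}$ and is symmetric about $p$. So its integral against $\rho$ over the simplex is $k^{-3}\rho(p)+O(k^{-5})$ if $p$ is interior, and $\frac12k^{-3}\rho(p)+O(k^{-4})$ if $p$ is interior to a facet. There are $O(k)$ other vertices. Adding the two halves gives
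$$\sum_{\Sigma_k}\rho G-\frac12\sum_{\Sigma_k\cap\partial\Sigma}\rho G\le k^3\int_\Sigma\rho G\,dp+O(k),$$
with equality for constant $G$. The second sum is a Riemann sum.
\end{proof}

\section{Construction of the quadric bundles}\label{sec:constr}

\subsection{The polarisation}

Let $B=C_1\times\dots\times C_g$ be a product of $g\ge2$ elliptic curves. Let $N=N_1\boxtimes\dots\boxtimes N_g$ with $\deg N_h=2$ for all $h$. Let $M$ be the pullback of $M_1\boxtimes M_2$ from $C_1\times C_2$, where $\deg M_1=2$ and $\deg M_2=-2$. We assume throughout that
\begin{equation}\label{A}\tag{$\mathcal A$}
N_1\otimes M_1^{-1}\text{ and }N_2\otimes M_2\text{ are not torsion.}
\end{equation}
Both of these bundles have degree zero, so this is a very general condition.

For $P\in\Pic^0(B)$ consider the split bundle
$$N\otimes(P\oplus M\oplus\OO\oplus M^{-1}\oplus P^{-1}).$$
Local frames of $N,M,P$ give frames $y_+,x_+,z,x_-,y_-$ of the five summands, in this order. The quadric
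$$q=x_+x_-+y_+y_--z^2$$
is well defined up to a unit. Local sections $(\alpha_+,\gamma,\alpha_-)$ of $\mathfrak u=P\otimes(M^{-1}\oplus\OO\oplus M)$ act by the substitutions
\begin{equation}\label{eq:subst}
\begin{gathered}
y_+\mapsto y_+,\qquad x_\pm\mapsto x_\pm+\alpha_\pm y_+,\qquad z\mapsto z+\gamma y_+,\\
y_-\mapsto y_--\alpha_-x_+-\alpha_+x_-+2\gamma z+(\gamma^2-\alpha_+\alpha_-)y_+.
\end{gathered}
\end{equation}
These fix $q$ and compose additively. So a class $\eta=(\alpha_+,\gamma,\alpha_-)\in H^1(B,\mathfrak u)$ twists the split bundle into a bundle $E$, which still carries the quadric $q$. Put
$$X=X(P,\eta)=\{q=0\}\subset\PP(E),\qquad L=\OO_{\PP(E)}(1)|_X.$$
Then $\pi\colon X\to B$ is a smooth bundle of quadric threefolds, and $n=\dim X=g+3$.

\begin{definition}
The class $\eta$ is \emph{admissible} if $\alpha_+$ has non-zero restriction to every translate of $C_1$ in $B$, and $\alpha_-$ has non-zero restriction to every translate of $C_2$.
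\end{definition}

\begin{lemma}
If $\eta$ is admissible then $E$ is ample, and hence so is $L$.
\end{lemma}
\begin{proof}
Let $E_\pm$ be the quotient of $E$ by the subbundle spanned by $y_+,z,x_\mp$. It is an extension
$$0\to N\otimes M^{\pm1}\to E_\pm\to N\otimes P^{-1}\to0$$
with class $-\alpha_\mp$, up to the choice of sign convention.

On a translate of $C_2$, the bundle $E_+$ is a non-split extension of a line bundle of degree $2$ by one of degree $0$. All its quotients therefore have positive degree, so it is ample there \cite{Ha}. Thus $\OO_{\PP(E_+)}(1)$ is relatively ample over $\prod_{h\ne2}C_h$. Let $H=\boxtimes_{h\neq2}N_h$. Then $\OO_{\PP(E_+)}(1)\otimes H^c$ is ample for large $c$. It is nef for $c=-1$, since $E_+\otimes H^{-1}$ is an extension of nef line bundles. Hence $E_+$ is ample, and by symmetry so is $E_-$.

Now let $C\to B$ be a map from a smooth projective curve, and let $\Lambda$ be a quotient line bundle of $E|_C$. If $y_+$ has non-zero image in $\Lambda$ then $\deg\Lambda\ge N\cdot C$. Otherwise $\Lambda$ is a quotient of $E/\langle y_+\rangle$, which has subbundles $N\otimes M$, $N$ and $N\otimes M^{-1}$. If $N$ has non-zero image, or if both the others do, then again $\deg\Lambda\ge N\cdot C$. In the remaining cases $\Lambda$ is a quotient of $E_+$ or $E_-$. So $\deg\Lambda\ge\epsilon N\cdot C$ for a uniform $\epsilon>0$. This says that $E\otimes N^{-\epsilon}$ is nef, so $E$ is ample.
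\end{proof}

The main work of the paper is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{A}. For every $P\in \Pic^0(B)$ and every admissible $\eta$, the polarised manifold $(X(P,\eta),L)$ is K-stable.
\end{theorem}

\subsection{Two valuations}\label{sec:val}

The sheaf $\pi_*L^k$ is the degree $k$ part of $S^\bullet E/(q)$. Grade the local monomials by $(a,b)\in\ZZ^2$, where $x_\pm$ has degree $(\pm1,0)$, $y_\pm$ has degree $(0,\pm1)$, and $z$ has degree $0$. We refine this grading in two ways, each time using a local basis of $\pi_*L^k$ indexed by $p=(i,j,l)\in k\Sigma\cap\ZZ^3$. The sign $\pm$ below is that of $l$.
$$\begin{array}{lll}
\text{Type I:}& x_+^ix_-^jy_\pm^{|l|}z^{k-i-j-|l|},& (a,b)=(i-j,\,l).\\[2pt]
\text{Type II:}& y_+^iy_-^jx_\pm^{|l|}z^{k-i-j-|l|},& (a,b)=(l,\,i-j).
\end{array}$$
For either type we regard $a,b$ as linear functions of $p$, and we order $\ZZ^3$ lexicographically by $(b,a,i+j)$.

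By the relation $q=0$, the product of the basis elements indexed by $p$ and $p'$ is the one indexed by $p+p'$, plus terms of larger index. The substitutions \eqref{eq:subst} only add terms with larger $b$. So the least index occurring in a section defines a valuation $\nu$, and filters $\pi_*L^k$ by subbundles. The successive quotients are the line bundles
$$\Lambda_{k,p}=N^k\otimes M^a\otimes P^b.$$
We use this notation for all $(k,p)\in\ZZ\times\ZZ^3$.

On $\Sigma$ put
$$\ell_1=1+a,\qquad \ell_2=1-a,\qquad \ell_h=1\ \ (h\ge3),\qquad\rho=\textstyle\prod_h\ell_h=1-a^2.$$
The degree of $\Lambda_{k,p}$ on $C_h$ is $2k\ell_h(p/k)$. So for $p\in k\Sigma$ it is ample if $|a|<k$. If $|a|=k>0$ then $b=0$, and by \eqref{A} it has no cohomology at all. In particular
\begin{equation}\label{eq:null}
H^0(B,\Lambda_{k,p})=0\quad\text{if }p\in k\Sigma\text{ and }|a|=k>0.
\end{equation}
In both cases $H^1$ vanishes, so
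\begin{equation}\label{eq:gr}
\gr_\nu R_k=\bigoplus_{p\in k\Sigma\cap\ZZ^3}H^0(B,\Lambda_{k,p}),\qquad h^0(\Lambda_{k,p})=(2k)^g\rho(p/k).
\end{equation}
For non-zero $s\in R_k$ we write $\ini(s)\in H^0(B,\Lambda_{k,\nu(s)})$ for its initial term. It is multiplicative.

Fix a very general point of $B$. Take the lexicographic order of vanishing $v\in\ZZ^g$ of $\ini(s)$ in product coordinates at this point. This refines $\nu$ to a valuation $\hat\nu=(\nu,v)$ with one-dimensional leaves. At a general point of an elliptic curve, the sections of a line bundle of degree $d>0$ vanish to orders $0,\dots,d-1$. So the values of $\hat\nu$ on $R_k$ are exactly the $(p,v)$ with $0\le v_h<2k\ell_h(p/k)$. The body of the value semigroup is the polytope
$$\Delta=\{(p,v):\ p\in\Sigma,\ 0\le v_h\le2\ell_h(p)\}.$$

Let $X_e$ be the pullback of $X$ under multiplication by $e$ on $B$. Everything in this subsection holds for $X_e$, with the factor $2$ in the degrees replaced by $2e^2$.

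\section{Estimating the Futaki invariant}

Fix a normal ample test configuration for $(X,L)$, with filtration $F$, and fix one of the two types. Let $\varphi(k,p,v)$ be the largest weight of a section $s\in R_k$ with $\hat\nu(s)=(p,v)$. These numbers are the weights of a basis adapted to both $F$ and $\hat\nu$, and $\varphi$ is superadditive. Let $\mathcal G$ be its concave transform on $\Delta$. For $p\in\Sigma$ and $u\in[0,1]^g$ put
$$\Phi(p,u)=\mathcal G\big(p,2\ell_1(p)u_1,\dots,2\ell_g(p)u_g\big),\qquad G(p)=\int_{[0,1]^g}\Phi(p,u)\,du.$$
Since the $\ell_h$ are affine, $\Phi$ is concave in $p$ and in $u$ separately. So $G$ is continuous and concave.

By (O2), the joint distribution of $(\nu/k,F/k)$ on an adapted basis converges to the image of the normalised measure $\rho\,dp\,du$ under $(p,\Phi)$. In particular $F_0=\int\rho G/\int\rho$.

\subsection{Two lower bounds}

For both types one finds $\int_\Sigma\rho\,dp=3/10$ and $\int_{\partial\Sigma}\rho\,d\sigma=5/2$. Define
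$$\mathcal M(f)=\int_{\partial\Sigma}f\rho\,d\sigma-\frac{25}3\int_\Sigma f\rho\,dp,\qquad
\epsilon_k=\frac{\sum_{p\in\Sigma_k}\rho(p)\int\{k\Phi(p,u)\}\,du}{\sum_{p\in\Sigma_k}\rho(p)}\ge0 .$$
The term $\epsilon_k$ records the loss caused by the weights being integers.

\begin{proposition}\label{prop:bound}
For either type, $\DF\ge\frac{10}3\mathcal M(-G)+2\limsup_k\epsilon_k$.
\end{proposition}
\begin{proof}
Extend $F$ to $X_e$ by Lemma \ref{lem:cover}, and let $\Phi_e$ and $\bar w_e$ be the corresponding objects.

We first claim that $\Phi_e(p,\cdot)$ and $\Phi(p,\cdot)$ have the same distribution for every $p$. We have
$$H^0(X_e,L^k)=\bigoplus_{\theta}H^0(X,L^k\otimes\pi^*\theta),$$
where $\theta$ runs over the $e$-torsion line bundles on $B$. Both $F$ and $\nu$ are invariant under the deck group, so they respect this decomposition. Let $d_\theta(k,p,\lambda)$ be the dimension of the part of weight at least $\lambda$ in the $p$-th $\nu$-quotient of the summand $\theta$. Multiplication by a fixed non-zero section $s$ of $L^{k_0}\otimes\pi^*\theta$ gives
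$$d_{\OO}(k,p,\lambda)\le d_\theta\big(k+k_0,\,p+\nu(s),\,\lambda+F(s)\big).$$
A section twisted by $\theta^{-1}$ gives a similar inequality in the other direction. So every summand has the same limiting joint distribution of $(\nu/k,F/k)$. This proves the claim for almost every $p$, and continuity gives it for all $p$.

Now fix $p\in\Sigma_k$ with $\rho(p)>0$. On $X_e$, the weights of the basis vectors with $\nu=kp$ are at most the values of $\lfloor k\Phi_e(p,\cdot)\rfloor$ on a grid in $[0,1]^g$. The grid has $2e^2k\ell_h(p)$ equally spaced points in the $h$-th direction. By concavity this function has total variation $O(k)$ on each coordinate segment, uniformly in $e$. Replace sums by integrals one variable at a time, and use the claim. The mean of these weights is then at most
$$\int\lfloor k\Phi(p,u)\rfloor\,du+\frac{C'}{e^2}\sum_h\frac1{\ell_h(p)},$$
with $C'$ independent of $e,k,p$. The functions $\rho/\ell_h$ are bounded. Averaging over $p$ with weight $\rho$ and applying Lemma \ref{lem:EM} gives
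$$\bar w_e(k)\le k\frac{\sum_{\Sigma_k}\rho G}{\sum_{\Sigma_k}\rho}-\epsilon_k+\frac{C''}{e^2}\le kF_0+\frac53\mathcal M(G)-\epsilon_k+\frac{C''}{e^2}+o(1).$$
By Lemma \ref{lem:cover} the left side is $kF_0-\frac12\DF+o(1)$. Let $k\to\infty$ and then $e\to\infty$.
\end{proof}

From now on $\nu,\Phi,G,\mathcal M$ and $\epsilon_k$ refer to Type I. We use Type II only through the functional
$$\mathcal N(f)=\int_\Sigma f\rho\left(\frac6{1-|a|}-\frac{25}3\right)dp.$$

\begin{proposition}\label{prop:bound2}
We have $\DF\ge\frac{10}3\mathcal N(-G)$.
\end{proposition}
\begin{proof}
Let $G'$ be the function obtained from Type II. For that type, the slice of $\Sigma$ at fixed $a$ is a triangle with sides of lattice length $1-|a|$ and area $(1-|a|)^2/2$. The measure $d\sigma$ is the product of $da$ with lattice length on the perimeter of the slice.

For a convex function $f$ on such a triangle, the mean over the perimeter is at least the mean over the triangle. Indeed, coning from the centroid $o$ bounds the latter by $\frac13f(o)$ plus $\frac23$ of the former, and $f(o)$ is itself at most the former. So Proposition \ref{prop:bound} for Type II gives
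$$\DF\ge\frac{10}3\int_\Sigma(-G')\rho\left(\frac6{1-|a|}-\frac{25}3\right)dp.$$
Both valuations refine the same filtration by $(b,a)$. Hence the total weight of the basis vectors with a given value of $a$ is the same for both types. In the limit, $G$ and $G'$ have the same integral over almost every slice $a=\text{const}$, each taken in its own coordinates. The result follows.
\end{proof}

\subsection{An inequality for convex functions}

Put $m=1-i-j$, so that $\Sigma=\{|b|\le m\le1-|a|\}$ and $dp=\frac12\,da\,dm\,db$. Both $\mathcal M$ and $\mathcal N$ vanish on $1$, $a$ and $b$. Direct integration gives
\begin{equation}\label{eq:m}
\mathcal M(m)=\frac{11}{54},\qquad\mathcal N(m)=-\frac{13}{135}.
\end{equation}
So neither functional is non-negative on convex functions, but $26\mathcal M+55\mathcal N$ vanishes on all affine functions.

\begin{proposition}\label{prop:convex}
If $f$ is continuous and convex on $\Sigma$ then $26\mathcal M(f)+55\mathcal N(f)\ge0$, with equality only if $f$ is affine.
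\end{proposition}
\begin{proof}
Write $f$ as a function of $(a,m,b)$ and set
$$\bar f(a,m)=\frac14\int_{-1}^1\big(f(a,m,\beta m)+f(-a,m,\beta m)\big)\,d\beta.$$
This function is convex, and even in $a$. So $\partial_a\bar f\ge0$ on the triangle $\Omega=\{a,m\ge0,\ a+m\le1\}$. We have
\begin{align*}
\mathcal N(f)&=2\int_\Omega\bar f\,m\Big(6(1+a)-\frac{25}3(1-a^2)\Big)da\,dm,\\
\mathcal M(f)&\ge2\int_\Omega\bar f\,(1-a^2)\Big(1-\frac{25}3m\Big)da\,dm+4\int_0^1\bar f(1-m,m)\,m^2(2-m)\,dm.
\end{align*}
The last integral comes from the facets $i=0$ and $j=0$. On the facets $b=\pm m$ we have used that the mean of $f$ at the two ends of a segment in the $b$ direction is at least its mean on the segment. So equality in the second line forces $f$ to be affine in $b$. Combining the two lines,
\begin{equation}\label{eq:comb}
\frac32\big(26\mathcal M(f)+55\mathcal N(f)\big)\ge\int_\Omega\bar f\,\omega\,da\,dm+156\int_0^1\bar f(1-m,m)\,m^2(2-m)\,dm,
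\end{equation}
where $\omega=(1-a^2)(78-2025m)+990m(1+a)$.

Introduce the polynomials
\begin{align*}
U(m)&=m^2(52+149m-45m^2),\\
V(a,m)&=26+1617m-2328m^2+900m^3\\
&\qquad-(52+942m-270m^2)a-(675m-26)a^2.
\end{align*}
Expanding, one checks the identities
\begin{align*}
\omega&=\partial_m^2\big((1-a-m)U\big)-\partial_a(aV),\\
156m^2(2-m)&=U(m)+(1-m)V(1-m,m),\\
V(1-m,m)&=m^2(260-45m),\\
\partial_aV&=-52(1-a)-m(942-270m)-1350am.
\end{align*}
Clearly $U>0$ on $(0,1]$. The last two identities show that $V>0$ in the interior of $\Omega$. By the first two, integration by parts along vertical and horizontal segments turns the right side of \eqref{eq:comb} into
$$\int_\Omega(1-a-m)\,U\,\partial_m^2\bar f+\int_\Omega aV\,\partial_a\bar f .$$
Here $\partial_m^2\bar f$ is a non-negative measure on each vertical segment. No boundary term involves $\partial_m\bar f$, because $\bar f$ is continuous and convex and $(1-a-m)U$ vanishes at both ends of the segment. Both integrals are non-negative, which proves the inequality.

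If equality holds, $\bar f$ is independent of $a$ and affine in $m$. It is an average of the convex functions $(a,m)\mapsto f(\pm a,m,\beta m)$, so each of these is affine. Since $f$ is also affine in $b$, we get $f(a,m,\beta m)=f_0(a,m)+\beta f_1(a,m)$ with $f_0,f_1$ affine. As $f_1$ vanishes where $m=0$, it is a multiple of $m$. So $f$ is affine.
\end{proof}

Propositions \ref{prop:bound}, \ref{prop:bound2} and \ref{prop:convex} already show that $(X,L)$ is K-semistable.

\section{Test configurations with vanishing Futaki invariant}

Suppose now that $\DF=0$ and that the central fibre $\mathcal X_0$ is reduced. By (K3) and K-semistability, Theorem \ref{thm:main} follows once we show that such a test configuration is trivial.

The two lower bounds give $\mathcal M(-G)\le0$ and $\mathcal N(-G)\le0$. So $G$ is affine by Proposition \ref{prop:convex}. The opposite signs in \eqref{eq:m} force its coefficient of $m$ to vanish. Thus
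$$G=\xi_0+\xi_1a+\xi_2b$$
for some real numbers $\xi_0,\xi_1,\xi_2$. Then $\mathcal M(G)=0$, and Proposition \ref{prop:bound} gives $\epsilon_k\to0$. For $(k,p)\in r\ZZ\times\ZZ^3$ write $\xi(k,p)=\xi_0k+\xi_1a(p)+\xi_2b(p)$.

\subsection{Good sections}

Call a non-zero section $s\in R_k$ \emph{good} if $F(s)=\xi(k,\nu(s))$.

\begin{lemma}\label{lem:good}
We have $\Phi(p,u)=G(p)$, and $F(s)\le\xi(k,\nu(s))$ for every non-zero $s\in R_k$. All but $o(k^n)$ members of a basis of $R_k$ adapted to $F$ and $\hat\nu$ are good.
\end{lemma}
\begin{proof}
Suppose $\mathcal G$ depends on $v$. Then it has an interior point of differentiability at which some $\partial\mathcal G/\partial v_h$ is non-zero. The superdifferential of a concave function is upper semicontinuous. So on a small box in the variables $(p,u)$, the difference quotients of $\Phi$ in $u_h$ lie between $c$ and $2c$ for some $c\ne0$. On each segment of the box in this direction, $\{k\Phi\}\ge\frac12$ on a proportion at least $\frac14-O(1/k)$ of the segment. This contradicts $\epsilon_k\to0$. Hence $\Phi=G$, and the inequality for $F(s)$ follows from (O2).

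The mean of $a$ and of $b$ over an adapted basis is zero by \eqref{eq:gr}, and $F_0=\xi_0$. So by \eqref{eq:DF} the non-negative numbers $\xi(k,\nu(s))-F(s)$ have mean $O(1/k)$ over the basis. Each is at least the distance from $\xi(k,\nu(s))$ to $\ZZ$.

Suppose some $\xi(k_0,p_0)$ is at distance $\delta>0$ from $\ZZ$. Then for every $(k,p)$, one of $\xi(k,p)$ and $\xi(k+k_0,p+p_0)$ is at distance at least $\delta/2$ from $\ZZ$. The means in degrees $k$ and $k+k_0$ could then not both tend to zero. So $\xi$ is integer valued, and the last assertion follows.
\end{proof}

Let $A=\gr_FR=\bigoplus A_{k,\lambda}$. In what follows, \emph{homogeneous} refers to both gradings. Call $x\in A_{k,\lambda}$ good if it is the class of a good section $s$ of weight $\lambda$, and in that case put
$$\nu(x)=\nu(s),\qquad \ini(x)=\ini(s).$$
These do not depend on $s$. Indeed, if $s'\neq s$ is another choice then $\xi(k,\nu(s-s'))\ge F(s-s')>\lambda$. So $\nu(s-s')$ is neither $\nu(s)$ nor $\nu(s')$, and the initial terms of $s$ and $s'$ must cancel.

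By the inequality in Lemma \ref{lem:good}, a product of good sections is good. So a product of good elements of $A$ is good, in particular non-zero, and $\ini$ is multiplicative on good elements.

Let $S_{k,\lambda}\subset R_k$ be the span of the good basis vectors of weight $\lambda$. All its non-zero elements are good, and we also regard it as a subspace of $A_{k,\lambda}$. By Lemma \ref{lem:good}, $S_k=\bigoplus_\lambda S_{k,\lambda}$ has codimension $o(k^n)$ in $A_k$.

\subsection{Initial terms on the central fibre}

We now extend $\nu$ and $\ini$ to all of $A$. Let $x\in A_{k,\lambda}$ be non-zero. As $\mathcal X_0$ is reduced and of pure dimension $n$, the annihilator of $x$ has codimension at least $ck'^n$ in $A_{k'}$ for some $c>0$ and all large $k'$. On the other hand, the graded subspace $\{y\in S_{k'}:xy\in S_{k+k'}\}$ has codimension $o(k'^n)$. So there is a good $y$ for which $xy$ is good. Define
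$$\nu(x)=\nu(xy)-\nu(y),\qquad\ini(x)=\ini(xy)/\ini(y).$$
Thus $\ini(x)$ is a non-zero \emph{rational} section of $\Lambda_{k,\nu(x)}$, and
\begin{equation}\label{eq:level}
\xi(k,\nu(x))=\lambda.
\end{equation}
The definition does not depend on $y$, as one sees by considering $xyy'$. If $xy$ and $x'y'$ are good then so is $xx'yy'$. Hence $xx'\ne0$, and $\nu(xx')=\nu(x)+\nu(x')$ and $\ini(xx')=\ini(x)\,\ini(x')$.

The same dimension count gives a single good $y$ with $A_{k,\lambda}\,y\subset S_{k+k'}$. Multiplication by $y$ then embeds $A_{k,\lambda}$ linearly in $R_{k+k'}$, shifting $\nu$ and $\ini$ by those of $y$. In particular $\nu(x+x')\ge\min(\nu(x),\nu(x'))$ on $A_{k,\lambda}$.

\begin{lemma}\label{lem:regular}
For every non-zero $x\in A_{k,\lambda}$ we have $\nu(x)\in k\Sigma$, and $\ini(x)$ is a regular section of $\Lambda_{k,\nu(x)}$.
\end{lemma}
\begin{proof}
Let $D\subset B$ be any prime divisor. Complete it to a flag of subvarieties through a smooth point of $D$, as in \cite{LM}. Applying the valuation of this flag to initial terms refines $\nu$ to a $\ZZ^n$-valued valuation $\nu_D$, whose fourth coordinate is the order along $D$.

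Let $\Gamma$ be the value semigroup of $\nu_D$ on $R$. It generates $r\ZZ\times\ZZ^n$ and has $\#\Gamma_k=\dim R_k$. Its body $\Delta_D$ is bounded and lies in $\Sigma\times\mathbb R_{\ge0}^g$. Let $\Gamma'$ be the value semigroup of $\nu_D$ on the homogeneous elements of $A$. The embeddings of the spaces $A_{k,\lambda}$ described above show that $\#\Gamma'_k\le\dim A_k=\dim R_k$.

The semigroup $\Gamma\cap\Gamma'$ contains the values taken on the spaces $S_{k,\lambda}$. These number $\dim S_k$ in degree $k$, because by \eqref{eq:level} different $\lambda$ give different values. So $\Gamma\cap\Gamma'$ contains all but $o(k^n)$ elements of $\Gamma_k$. It therefore generates the whole lattice, and by (O1) its body is $\Delta_D$.

Now adjoin $(k,\nu_D(x))$ to $\Gamma\cap\Gamma'$. The resulting semigroup lies in $\Gamma'$ and has a bounded body containing $\Delta_D$. By (O1) this body has volume at most that of $\Delta_D$, so it equals $\Delta_D$. Hence $\nu_D(x)\in k\Delta_D$. This says that $\nu(x)\in k\Sigma$ and that $\ini(x)$ has no pole along $D$.
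\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\xi_1=\xi_2=0$ then $\Phi$ is constant, and the test configuration is trivial by (K2). Suppose instead that $(\xi_1,\xi_2)\ne(0,0)$.

By \eqref{eq:level}, the values of $(b,a)$ on $A_{k,\lambda}$ lie on a line whose direction does not depend on $(k,\lambda)$. Along such a line $a$ is a monotone, possibly constant, function for the lexicographic order. So there is a sign, independent of $(k,\lambda)$, such that $\kappa(x)=\pm a(\nu(x))$ satisfies
$$\kappa(xx')=\kappa(x)+\kappa(x'),\qquad\kappa(x+x')\ge\min(\kappa(x),\kappa(x')).$$
In the inequality $x$ and $x'$ have the same bidegree.

By (K1), $A$ is generated by finitely many homogeneous elements $x_h$, of degrees $k_h>0$. Lemma \ref{lem:regular} and \eqref{eq:null} give $\kappa(x_h)>-k_h$. So there is a $\delta>0$ such that $\kappa\ge-(1-\delta)k$ on every $A_{k,\lambda}\setminus\{0\}$. But by \eqref{eq:gr}, a fixed positive proportion of an adapted basis of $R_k$ has $\pm a<-(1-\delta)k$ for large $k$. By Lemma \ref{lem:good} some of these basis vectors are good. This is a contradiction.
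\end{proof}

\section{Examples}

Fix $g=n-3$ and line bundles $N,M$ satisfying \eqref{A}, and let $P$ be pulled back from $C_1$. Admissible classes then exist. Indeed, $P\otimes M$ is the pullback of $\Theta_1\boxtimes\Theta_2$, where $\Theta_1$ has degree $2$ and $\Theta_2$ has degree $-2$. Take bases $s_1,s_2$ of $H^0(C_1,\Theta_1)$ and $e_1,e_2$ of $H^1(C_2,\Theta_2)$, and put
\begin{equation}\label{eq:alpha}
\alpha_-=s_1\otimes e_1+s_2\otimes e_2 .
\end{equation}
Since $s_1$ and $s_2$ have no common zero, $\alpha_-$ is non-zero on every translate of $C_2$. Define $\alpha_+$ in the same way, with the two curves exchanged. The class $\gamma\in H^1(B,P)$ may be chosen freely.

\subsection{Automorphisms}

\begin{proposition}\label{prop:aut}
Let $\eta$ be admissible and $X=X(P,\eta)$. If $P$ is non-trivial then $\Aut(X,L)$ is finite. If $P$ is trivial then $\Aut^0(X,L)\cong\mathbb G_a$.
\end{proposition}
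\begin{proof}
The map $\pi$ is the Albanese map of $X$. So an element of $\Aut(X,L)$ induces an automorphism of the variety $B$ preserving $\det\pi_*L=N^5$. These form a finite group $\Aut(B,N^5)$. Hence the Lie algebra of $\Aut(X,L)$ is the space $H^0(B,\mathfrak{so}(E))$ of vertical vector fields.

The bundle $\mathfrak{so}(E)$ is filtered by $b$. Starting from the subbundle, the graded pieces are
$$\mathfrak u,\qquad\mathfrak l=\OO^{\oplus2}\oplus M\oplus M^{-1},\qquad\mathfrak u^-=P^{-1}\otimes(M^{-1}\oplus\OO\oplus M).$$
The connecting maps between consecutive pieces are given by bracket with $\eta$. No twist of $M^{\pm1}$ by $\Pic^0(B)$ has a non-zero section.

If $\mathfrak u^-$ has a non-zero section, then $P$ is trivial and the section is a root vector for the root $(a,b)=(0,-1)$. The classes $\alpha_\pm$ belong to the roots $(\mp1,1)$, and $(\mp1,0)$ are also roots. So its image in $H^1(\mathfrak l)$ has non-zero multiples of $\alpha_\pm$ among its components, and it does not lift.

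The sections of $\mathfrak l$ form the Cartan subalgebra. The roots $(\mp1,1)$ are independent and $\alpha_\pm\ne0$, so these sections inject into $H^1(\mathfrak u)$.

Therefore $H^0(\mathfrak{so}(E))=H^0(\mathfrak u)=H^0(B,P)$. When $P$ is trivial, this line integrates to the group of substitutions \eqref{eq:subst} with $\alpha_\pm=0$ and $\gamma$ constant, which is $\mathbb G_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aut}]
Take $P$ trivial, and apply Theorem \ref{thm:main} and Proposition \ref{prop:aut}.
\end{proof}

\subsection{Chow instability}

\begin{proof}[Proof of Theorem \ref{thm:chow}]
Take $P$ non-trivial and $\eta$ admissible. Then $(X,L)$ is K-stable with finite automorphism group.

For a section $s$, let $W(s)$ be the least value of $b$ among the monomials in its local expansions, and $W'(s)$ the least value of $2b+a$. The substitutions \eqref{eq:subst} only add terms for which both quantities are larger, so $W$ and $W'$ are well-defined valuations.

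Fix $k$ with $L^k$ very ample, and filter $R_k$ by $W$. By \eqref{eq:gr} the mean weight is $\bar w(k)=0$. Let $s\in R_k$. The terms of $s$ with $b=W(s)$ form a global section of a graded piece of $\pi_*L^k$, and this piece is a direct sum over $a$. By \eqref{eq:null} these terms have $|a|\le k-1$. All other terms have $b\ge W(s)+1$ and $|a|\le k$. Hence
$$W'(s)\ge2W(s)-(k-1)\qquad\text{for }s\in R_k.$$

Let $F$ be the filtration induced on $R_{mk}$. Multiplying these inequalities out gives $F\le W$ and $2F\le W'+m(k-1)$. If $(a,b)$ are the coordinates of $\nu(s)$, then $W(s)=b$ and $W'(s)\le2b+a$. So
$$F(s)\le b+\tfrac12\min\{0,\,a+m(k-1)\}\qquad\text{for }s\in R_{mk}.$$
Averaging over a basis adapted to $F$ and $\nu$, and using \eqref{eq:gr}, we obtain
$$\lim_{m\to\infty}\frac{\bar w(mk)}m\le\frac{5k}3\int_\Sigma\min\Big\{0,\,a+1-\frac1k\Big\}\rho\,dp<0=\bar w(k).$$
This violates \eqref{eq:mumford}, so the embedding is not Chow semistable.
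\end{proof}

\subsection{Non-uniqueness of limits}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Let $T$ be a small affine neighbourhood of the origin in $\Pic^0(C_1)$, with a function $\tau$ whose only zero is a simple one at the origin. Let $\mathcal P$ be the pullback to $B\times T$ of the Poincar\'e bundle. After shrinking $T$, the bases used in \eqref{eq:alpha} can be chosen to vary regularly over $T$. This gives classes $\alpha_\pm\in H^1(B\times T,\mathcal P\otimes M^{\mp1})$ that are admissible on every fibre.

Let $\gamma\in H^1(B\times T,\mathcal P)$ be the image of $1\in H^0(B,\OO_B)$ under the connecting map of
$$0\to\mathcal P\xrightarrow{\ \tau\ }\mathcal P\to\OO_{B\times\{0\}}\to0.$$
Then $\tau\gamma=0$, so $\gamma$ vanishes over $T\setminus\{0\}$. Its restriction $\gamma_0\in H^1(B,\OO_B)$ to the central fibre is the Kodaira--Spencer class of $\mathcal P$, which is non-zero.

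Perform the construction of Section \ref{sec:constr} over $B\times T$ with the class $(\alpha_+,c\gamma,\alpha_-)$, and call the result $\mathcal Y_c$. These families are isomorphic over $T\setminus\{0\}$. Theorem \ref{thm:main} and Proposition \ref{prop:aut} now give the first two properties.

Let $X_c\subset\PP(E_c)$ be the central fibre of $\mathcal Y_c$. Suppose there is a polarised isomorphism $X_c\to X_{c'}$ covering the identity of $B$. It gives an isomorphism between $E_c$ and $E_{c'}$, which we scale to preserve $q$. By the proof of Proposition \ref{prop:aut}, $H^0(\mathfrak{so}(E_c))$ is spanned by the operator $\partial$ with
$$\partial y_-=2z,\qquad\partial z=y_+,\qquad \partial x_\pm=\partial y_+=0.$$
So the isomorphism preserves the image $\langle y_+\rangle$ and the kernel $\langle y_+,x_+,z,x_-\rangle$ of $\partial^2$.

There are no non-zero maps between distinct members of $M,\OO,M^{-1}$. So on the graded pieces the isomorphism acts by
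$$y_+\mapsto\mu y_+,\qquad x_\pm\mapsto\zeta^{\pm1}x_\pm,\qquad z\mapsto\pm z,$$
for constants $\mu,\zeta$. The class of $\ker\partial^2$, as an extension of $N\otimes(M\oplus\OO\oplus M^{-1})$ by $\langle y_+\rangle$, is $(\alpha_+,c\gamma_0,\alpha_-)$. Comparing these classes for $c$ and $c'$ gives $\mu\zeta=\mu\zeta^{-1}=1$ and $c'=\pm\mu c$. Hence $\mu=\pm1$ and $c'=\pm c$.

Any polarised isomorphism between central fibres covers an element of the finite group $\Aut(B,N^5)$. So each isomorphism class contains $X_c$ for at most $2\,|\Aut(B,N^5)|$ values of $c$, which proves the third property.
\end{proof}

\begin{remark}
The limits in Theorem \ref{thm:sep} have $\Aut^0\cong\mathbb G_a$. We do not know whether two non-isomorphic K-stable limits can both have finite automorphism group, nor whether any of the three theorems holds in dimension less than five.
\end{remark}

\end{document}
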